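# Quasi-periodic vibrations of nonlinear plates of arbitrary shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct small amplitude time quasi-periodic solutions, with any number of frequencies, of the autonomous nonlinear plate equation. The plate is an *arbitrary* closed surface or an *arbitrary* bounded Lipschitz domain of the plane. We assume no symmetry, no integrability of the geodesic flow and no gaps in the spectrum, and we add no external parameters. The solutions bifurcate from any finite set of simple modes satisfying a twist condition. They exist for all masses outside a countable set and for a set of amplitudes of asymptotically full measure.

## 1. Introduction

A central question about Hamiltonian PDEs is whether superpositions of finitely many linear modes survive a nonlinearity, in the form of exact quasi-periodic solutions. On an interval this has been understood since the works of Kuksin [16] and Wayne [21]. On compact manifolds of higher dimension it has been proved for tori, spheres and other homogeneous spaces, whose eigenvalues and eigenfunctions are explicit. We review these results at the end of the section. For a general domain or manifold we know of no construction of solutions with several independent frequencies, for an equation with a local nonlinearity.

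In this paper we give such a construction for the plate equation in two space dimensions, see Theorem 1.1. This small divisor problem presents three obstacles:

- (i) the eigenvalues have no known gap structure, and there are no selection rules for products of eigenfunctions;
- (ii) the union bound for the second order Melnikov conditions diverges;
- (iii) the equation is autonomous, and its linearization is not monotone in the available parameters.

**The plate equation.** We consider

$$u_{tt}+A_0u+mu+f(x,u)=0,\qquad x\in M,\quad m>0, \tag{1.1}$$

where $A_0=\Delta^2$ in one of the following settings:

- (a) $M$ is a smooth closed connected Riemannian surface;
- (b) $M\subset\mathbb R^2$ is a bounded Lipschitz domain, with the clamped conditions $u=\partial_nu=0$;
- (c) $M$ is as in (b), and $A_0$ is the square of the Dirichlet Laplacian.

The real function $f$ is measurable in $x$ and smooth in $u$. Each $u$-derivative is bounded on $M\times[-1,1]$, and

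$$f(x,u)=a(x)u^3+O(u^4).$$

We use only that $A_0\ge0$ is a real self-adjoint operator with compact resolvent on $L^2(M)$, that $|M|<\infty$, and the following two properties. Here $\lambda_j$ are the eigenvalues of $A_0$, repeated with multiplicity.

**(H1)** $D(A_0)\subset L^\infty(M)$.

**(H2)** For some $b\in[\frac12,\frac23)$ and all $N\ge1$, $W\ge0$,
$$\#\{j:\ N\le\sqrt{\lambda_j}\le N+W\}\le C(W+N^b).$$

Property (H1) is standard in dimension two. Property (H2) follows from the Weyl law $\#\{j:\sqrt{\lambda_j}\le N\}=\frac{|M|}{4\pi}N+O(N^b)$. This law holds with $b=\frac12$ in case (a) [15], and with any $b>\frac12$ in cases (b) and (c) [17].

**Linear oscillations.** The linear frequencies are $\mu_j:=\sqrt{\lambda_j+m}$. Fix real normalized eigenfunctions $\phi_1,\dots,\phi_\nu$ belonging to distinct *simple* eigenvalues, and call $\bar\omega_1,\dots,\bar\omega_\nu$ their frequencies. The other eigenvalues may have any multiplicity. For $f=0$ the equation has the solutions $U_*(\bar\omega t,x)$, where

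$$U_*(\varphi,x):=\sum_{i=1}^\nu\sqrt{\xi_i}\,\cos\varphi_i\;\phi_i(x),\qquad \xi\in[1,2]^\nu .$$

The *twist matrix* is

$$\mathcal A_{ik}:=\tfrac34(2-\delta_{ik})\int_M a\,\phi_i^2\phi_k^2\,dx .$$

**Theorem 1.1 (KAM for plates of arbitrary shape).** *Assume (H1)–(H2), as in cases (a)–(c). There is a countable set $\mathcal N\subset(0,\infty)$, depending only on the spectrum of $A_0$, with the following property. Let $m\notin\mathcal N$, $\nu\ge1$ and $\det\mathcal A\ne0$. Then, for $\varepsilon>0$ small:*

1. *there is a Borel set $\mathcal G_\varepsilon\subset[1,2]^\nu$ with $|\mathcal G_\varepsilon|\to1$ as $\varepsilon\to0$;*
2. *for any $\xi\in\mathcal G_\varepsilon$, equation (1.1) has a solution*
$$u(t,x)=\sqrt\varepsilon\,\big(U_*+r\big)(\omega t,x),\qquad \omega_i=\bar\omega_i+\varepsilon\frac{(\mathcal A\xi)_i}{2\bar\omega_i}. \tag{1.2}$$
*The frequencies $\omega_i$ are rationally independent, $r\in C^\infty(\mathbb T^\nu,D(A_0))$, and $r\to0$ in $C^2(\mathbb T^\nu,D(A_0))$ as $\varepsilon\to0$, uniformly in $\xi\in\mathcal G_\varepsilon$.*

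We add some remarks on the statement.

1) *The hypotheses.* The function $a\mapsto\det\mathcal A$ is a polynomial. Let $a$ concentrate at a point where no $\phi_i$ vanishes. Up to invertible diagonal factors, $\mathcal A$ then tends to the matrix $(2-\delta_{ik})$, whose eigenvalues are $2\nu-1$ and $-1$. So the twist condition holds for an open dense set of continuous $a$. A generic closed surface has simple spectrum [19]. For such a surface and a generic $a$, the theorem applies to *every* finite set of modes.

2) *Scope.* Properties (H1)–(H2) also hold for the Kirchhoff Laplacian of any compact metric graph, so the theorem covers the Klein–Gordon equation on such graphs. We use that the nonlinearity in (1.1) is smoothing of order two. We make no claim about the wave or Schrödinger equation on general surfaces, nor about linear stability.

The proof rests on three points.

3) *Clusters of singular sites.* A linear frequency of size $N$ produces a resonance of width $\varepsilon/N$. Proposition 3.1 shows that, for most $\xi$, the corresponding Fourier sites form clusters of size at most $N^{2/3}$, separated by a power of $N$. This replaces the arithmetic separation lemmas used on homogeneous spaces, and it needs only (H2). The reason is that a long chain of resonances must use three independent directions, which has small probability.

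4) *Multiscale analysis.* We follow the tradition of Fröhlich–Spencer [12], Craig–Wayne [9] and Bourgain [7]. As in Berti–Bolle [3], all bounds are polynomial and decay is recovered from $L^2$ estimates. Double resonances are removed only at distances larger than the size of the clusters.

5) *Signs.* Resonances at positive and at negative frequencies are kept apart at every scale. A quadratic form of Krein type is then definite on the approximate kernel, and this replaces monotonicity in a parameter. The tangential resonances are controlled by the classical remark that $\partial_{\varphi_i}U$ almost solves the linearized equation.

**Literature on quasi-periodic solutions in higher dimension.** On tori, the Schrödinger and wave equations were treated by Bourgain [7], Eliasson–Kuksin [11], Procesi–Procesi [18], Wang [20] and Berti–Bolle [3, 4]. The closest predecessors of Theorem 1.1 are the results for the beam equation on $\mathbb T^d$ by Geng–You [13] and Eliasson–Grébert–Kuksin [10].

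Beyond tori, Berti–Bolle–Procesi [5] obtained periodic solutions on Zoll manifolds. Berti–Corsi–Procesi [6] obtained forced quasi-periodic solutions on compact Lie groups and homogeneous spaces, and Chen–Gao–Jiang–Li [8] treated the forced beam equation on such groups. Grébert–Paturel [14] constructed invariant tori for the Klein–Gordon equation on spheres, with external parameters. On arbitrary compact manifolds, Bambusi–Bernier–Grébert–Imekraz [2] proved stability results for long but finite times.

## 2. Functional setting

Set $A:=A_0+m$. The numbers $\mu_j$ satisfy the same bound (H2) as the $\sqrt{\lambda_j}$. The following standard lemma (cf. [1]) defines the set $\mathcal N$.

**Lemma 2.1 (Non-degeneracy).** *For all $m>0$ outside a countable set, the distinct values among the $\mu_j$ are linearly independent over $\mathbb Q$.*

*Proof.* Take distinct eigenvalues $\lambda^{(1)},\dots,\lambda^{(r)}$ and $c\in\mathbb Q^r\setminus\{0\}$. The first $r$ derivatives of $m\mapsto\sum_i c_i(\lambda^{(i)}+m)^{1/2}$ cannot all vanish at a point, by the Vandermonde determinant in the variables $(\lambda^{(i)}+m)^{-1}$. This analytic function therefore has countably many zeros. ∎

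**The rescaled equation.** Write (1.2) as $\omega=\bar\omega+\varepsilon\mathcal B\xi$, where $\mathcal B$ is invertible. We look for $u=\sqrt\varepsilon\,U(\omega t,x)$, with $U$ real and even in $\varphi$, solving

$$\mathcal F(U):=\varepsilon^{-1}\big((\omega\cdot\partial_\varphi)^2+A\big)U+g(x,U)=0,\qquad g(x,U):=\varepsilon^{-3/2}f(x,\sqrt\varepsilon U).$$

On bounded sets $g=aU^3+O(\sqrt\varepsilon)$, together with all $U$-derivatives.

Let $Q$ be the orthogonal projector onto the span of the functions $e^{\pm i\varphi_i}\phi_i$. For $U=\sum_i y_i\cos\varphi_i\,\phi_i$ a direct computation gives

$$Q\mathcal F(U)=\sum_i y_i\sum_k\mathcal A_{ik}(y_k^2-\xi_k)\cos\varphi_i\,\phi_i+O(\sqrt\varepsilon). \tag{2.1}$$

By Lemma 2.1 and the simplicity of the chosen eigenvalues, $(\omega\cdot\partial_\varphi)^2+A$ is uniformly invertible on the trigonometric polynomials of degree at most 3 in the range of $1-Q$. Hence

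$$U_0:=U_*-\varepsilon\big((\omega\cdot\partial_\varphi)^2+A\big)^{-1}(1-Q)(aU_*^3)\quad\text{satisfies}\quad \mathcal F(U_0)=O(\sqrt\varepsilon). \tag{2.2}$$

**Norms.** We identify a function of $\varphi$ with its Fourier coefficients $h(\ell)\in L^2(M)$, indexed by *sites* $\ell\in\mathbb Z^\nu$. We write $|h(\ell)|$ for the norm in $L^2(M)$ and $\|h\|$ for the $\ell^2$ norm. Sequences on which an operator containing $A$ acts take values in $D(A)$.

On $\mathbb Z^\nu$ we use the sup norm, with $\langle\ell\rangle:=\max\{1,|\ell|\}$, balls $B(\ell,R)$, and $B_R:=B(0,R)$. The restriction to $B_R$ is $\Pi_R$, and $\Pi_R^\perp:=1-\Pi_R$.

For an $X$-valued function of $(\xi,\varphi)$, the norm $\|\cdot\|_X^{\rm lip}$ is the supremum of its $X$-norm plus its Lipschitz constant in $\xi$. The bound (2.2) holds in $\|\cdot\|^{\rm lip}_{L^2}$. If $v$ is a real trigonometric polynomial of degree at most $R$ with $\|v\|^{\rm lip}_{D(A)}\le C$, then (H1), Bernstein's inequality and the chain rule give

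$$\|\Pi_{R'}^\perp g(v)\|^{\rm lip}_{L^\infty}\le C_k\,R^k(R')^{\nu-k}\qquad\text{for all }k>\nu. \tag{2.3}$$

**Constants.** Set

$$\gamma:=\frac{\frac23-b}{3\nu+4},\qquad \chi:=1000\,\nu,\qquad K_n:=K_0^{\chi^n}\quad(n\ge-1).$$

Exponents written $O(1)$ depend only on $\nu$. We fix an integer $\tau$ much larger than all of them, and put

$$p:=\nu+1+\lceil10\tau\chi/\gamma\rceil,\qquad s_0:=p+8\tau .$$

We denote by $C_*$ constants depending only on $A$, $a$ and the $\phi_i$, and we fix $\Gamma$ much larger than all of them. Then $K_0$ is taken large, and finally $\varepsilon\le\varepsilon_0(K_0)$.

Constants $C,c>0$ do not depend on $K_0$, $\varepsilon$ or $n$. The symbol $o(1)$ denotes a quantity tending to zero as $K_0\to\infty$, uniformly in everything else. The symbol $O(K^{-\infty})$ means $O(K^{-k})$ for every $k$.

**Singular sites.** For $\theta\in\mathbb R$ put $\theta_\ell:=\theta+\omega\cdot\ell$. A number $\theta$ is *singular* if $|\theta^2-\mu_j^2|<\Gamma\varepsilon$ for some $j$, and *regular* otherwise. A singular number is *tangential* if this $\mu_j$ is one of the $\bar\omega_i$, and *normal* otherwise. Any adjective defined for numbers is applied to a site $\ell$ when it holds for $\theta_\ell$.

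## 3. Separation of the singular sites

**Proposition 3.1 (Clusters).** *There is a Borel set $\mathcal O_{-1}\subset[1,2]^\nu$, whose complement has measure at most $CK_{-1}^{-\gamma}$, with the following property. Let $\xi\in\mathcal O_{-1}$ and let $\theta$ be singular with $|\theta|\ge K_{-1}$. Then every site reached from $0$ through singular sites, by steps of length at most $|\theta|^\gamma$, lies in $B_{|\theta|^{2/3}}$.*

*Proof.* By symmetry assume $N\le\theta<2N$, with $N$ dyadic. Set

$$D:=(2N)^\gamma,\qquad T:=N^{2/3},\qquad P:=\lfloor T/D\rfloor,\qquad \delta:=4\Gamma\varepsilon/N .$$

Let $\mathcal M$ be the set of values $\mu_j$ in $[N/4,4N]$, so that $\#\mathcal M\le CN$. For $\mu,\mu'\in\mathcal M$ write

$$\mu\xrightarrow{\,k\,}\mu'\qquad\text{if}\qquad|\omega\cdot k-(\mu'-\mu)|\le\delta .$$

Regard $\xi$ as uniformly distributed. For linearly independent $k_1,\dots,k_r\in B_D$, the variables $y_i:=\mathcal B\xi\cdot k_i$ are $O(D)$. Their joint density is at most $C$, because some $r\times r$ minor of the $k_i$ is a nonzero integer.

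Since $\omega\cdot k_i=\bar\omega\cdot k_i+\varepsilon y_i$, property (H2) gives, for fixed $\mu$ and any integer $t\neq0$,

$$\int_{|y_i|\le CD}\#\{\mu':\mu\xrightarrow{\,tk_i\,}\mu'\}\,dy_i\le\frac{2\delta}{\varepsilon|t|}\,C\big(D|t|+N^b\big)\le\frac CN\Big(D+\frac{N^b}{|t|}\Big). \tag{3.1}$$

We remove three sets of parameters.

*(i) There are at least $P$ triples $(\mu,\mu',k)$ with $0<|k|\le D$ and $\mu\xrightarrow{k}\mu'$.* By (3.1) the expected number of triples is at most $CD^{\nu+1}N^b$. So this event has probability at most $CD^{\nu+2}N^{b-2/3}$.

*(ii) One has $|\omega\cdot\ell|\le\delta$ for some $\ell$ with $0<|\ell|\le T$ lying in the real span of two vectors of $B_D$.* A plane contains at most $(2R+1)^2$ points of $B_R$, and each $\ell$ contributes $C/(N|\ell|)$. So the probability is at most $CD^{2\nu}T/N$.

*(iii) There are linearly independent $k_1,k_2,k_3\in B_D$, an integer $t$ with $0<|t|\le T$, and elements of $\mathcal M$ such that*

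$$\mu^0\xrightarrow{\,k_1\,}\mu^1\xrightarrow{\,tk_2\,}\mu^2\xrightarrow{\,k_3\,}\mu^3 .$$

Fix $\mu^1,\mu^2$ and integrate in $y_1$ and $y_3$. By (3.1) each integration gives a factor $CDN^{b-1}$. Integrating in $y_2$ and summing over $t$ and $\mu^1$ gives $C(DT+N^b\log N)\le CDT$. So the probability is at most $CD^{3\nu+3}N^{2b-4/3}$.

By the choice of $\gamma$, each of the three probabilities is at most $CN^{-\gamma}$. We define $\mathcal O_{-1}$ by removing these sets for all dyadic $N\ge K_{-1}/2$.

Let $\xi\in\mathcal O_{-1}$. It suffices to exclude a chain of distinct singular sites $\ell_0=0,\ell_1,\dots,\ell_P$ with steps of length at most $D$. Such a chain stays in $B_T$, so each $\theta_{\ell_i}$ is within $\delta/2$ of some $\mu^{(i)}\in\mathcal M$. Therefore

$$\mu^{(i)}\xrightarrow{\ \ell_{i'}-\ell_i\ }\mu^{(i')}\qquad\text{for all }i,i' .$$

Since (i) fails, two of the $\mu^{(i)}$ coincide. Since (ii) fails, the steps must then span a space of dimension at least three.

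Take a shortest run of consecutive steps that spans dimension three. Let $k_1$ and $k_3$ be its first and last steps, and let $E$ be the span of the steps in between. By minimality, $E+\mathbb Rk_1$ and $E+\mathbb Rk_3$ have dimension at most two, while their sum has dimension three. This forces $\dim E=1$.

So the intermediate steps add up to $tk_2$, where $k_2\in B_D$ is primitive and $|t|\le T$. Also $t\ne0$, because the sites are distinct. This is configuration (iii), which was removed. ∎

## 4. Proof of Theorem 1.1

We construct approximate solutions $U_n$, $n\ge0$, starting from (2.2). To $U_n$ we associate the truncated linearized operator

$$L_n(\theta):=\varepsilon^{-1}\big(A-\theta_\ell^2\big)+V_n,\qquad V_n:=\Pi_{r_n}\,\partial_Ug(U_n),\qquad r_n:=K_{n-1}^{\gamma/2}.$$

Here $V_n$ acts by convolution in $\ell$, with range $r_n$. The operator is symmetric. Translation by $\ell$ conjugates $L_n(\theta)$ to $L_n(\theta_\ell)$. We set

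$$\varrho_n(\theta):=\max\{K_n,\lceil|\theta|^{3/4}\rceil\}.$$

**Definition 4.1.** A number $\theta$ is *$n$-resonant* if $\|L_n(\theta)h\|<K_n^{-\tau}\|h\|$ for some $h$ supported in $B_{\varrho_n(\theta)}$. The norm on the left is taken over all of $\mathbb Z^\nu$.

Every singular number is *$(-1)$-bad*. For $n\ge0$, an $(n-1)$-bad number $\theta$ is *$n$-bad* in the following cases:

- $\theta$ is tangential and $\big||\theta|-\omega_i\big|\le\varepsilon K_n^{-\tau/4}$ for some $i$;
- $\theta$ is normal, and it is $n$-resonant or $|\theta|>K_{n+2}$.

A number has *level $n$* if it is $(n-1)$-bad but not $n$-bad.

The numbers $\pm\omega_i$ are $n$-bad for every $n$. A number of level $n$ satisfies $|\theta|\le K_{n+2}$.

**Theorem 4.2 (Nash–Moser iteration).** *For $K_0$ large and $\varepsilon\le\varepsilon_0(K_0)$, there are Borel sets $\mathcal O_{-1}\supset\mathcal O_0\supset\cdots$ and integers $s_0\le s_1\le\cdots$ tending to infinity, such that for all $n\ge0$:*

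$(\mathbf{S1})_n$ *For $\xi\in\mathcal O_{n-1}$ there is a real even trigonometric polynomial $U_n$, of degree at most $K_{n-1}$, with*
$$\|\mathcal F(U_n)\|^{\rm lip}_{L^2}\le K_n^{-s_n},\qquad \|U_n-U_{n-1}\|^{\rm lip}_{D(A)}\le2K_{n-1}^{3\tau-s_{n-1}}\quad(n\ge1).$$

$(\mathbf{S2})_n$ *If $\xi\in\mathcal O_{n-1}$ and $\theta$ has level $n$, then for every sequence $h$, with $\varrho=\varrho_n(\theta)$,*
$$|h(0)|\le K_n^{2\tau}\max_{B_\varrho}|L_n(\theta)h|+K_n^{-\tau}\max_{B_\varrho}|h| .$$

$(\mathbf{S3})_n$ *One has $|\mathcal O_{n-1}\setminus\mathcal O_n|\le K_n^{-1}$. Let $\xi\in\mathcal O_n$, and let $\theta$ and $\theta+\omega\cdot k$ both be $n$-bad, with $|\theta|\le K_{n+1}^3$ and $|k|\le K_{n+1}^2$. Then*
$$|k|\le\max\{K_n^2,|\theta|^{4/5}\}. \tag{4.1}$$

*Proof of Theorem 1.1.* Let $\mathcal G_\varepsilon$ be $\bigcap_n\mathcal O_n$, minus the null set where $\omega$ is rationally dependent. Its complement has measure at most $CK_{-1}^{-\gamma}$.

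By $(\mathbf{S1})_n$ and Bernstein's inequality, $U_n$ converges in $C^k(\mathbb T^\nu,D(A))$ for every $k$. The limit $U$ solves $\mathcal F(U)=0$, and $U-U_*=o(1)$ in $C^p$. It remains to let $K_0\to\infty$ slowly enough as $\varepsilon\to0$. ∎

The rest of the paper proves Theorem 4.2 by induction. Statement $(\mathbf{S1})_0$ is (2.2). From now on we fix $n\ge0$ and assume $(\mathbf{S1})_q$ for $q\le n$, together with $(\mathbf{S2})_q$ and $(\mathbf{S3})_q$ for $0\le q<n$. We always take $\xi\in\mathcal O_{n-1}$.

By $(\mathbf{S1})$ we have $U_n-U_*=o(1)$ in $C^p(\mathbb T^\nu,D(A))$, also in the Lipschitz norm. So the Fourier coefficients of $\partial_Ug(U_n)$ are $O(\langle k\rangle^{-p})$. By the choice of $p$ and $s_0$, for $q<n$,

$$\sum_k\langle k\rangle\|V_n(k)\|_{L^\infty}\le C_*,\qquad\sum_k\langle k\rangle\|V_n(k)-V_q(k)\|_{L^\infty}\le K_q^{-3\tau}, \tag{4.2}$$

$$\|V_n\|^{\rm lip}_{L^\infty}\le C,\qquad\|V_n-\partial_Ug(U_n)\|^{\rm lip}_{L^\infty}\le K_n^{-4\tau}. \tag{4.3}$$

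## 5. The linearized operator

### 5.1 Bad sites and good sites

**Lemma 5.1 (Nearby bad sites).** *Let $-1\le q<n$. Let $\theta$ and $\theta'=\theta+\omega\cdot k$ be $q$-bad, with $|\theta|\le K_{q+1}^3$ and $|k|\le K_{q+1}^2$. Then (4.1) holds with $q$ in place of $n$. Moreover, one of the following holds:*

- *$\theta$ and $\theta'$ are both normal and have the same sign;*
- *they are both tangential, close to $\sigma\omega_i$ and $\sigma'\omega_{i'}$ with $\sigma,\sigma'=\pm1$, and $k=\sigma'e_{i'}-\sigma e_i$.*

*Proof.* For $q=-1$ only finitely many $k$ and $\mu_j$ are involved. For $\varepsilon$ small we therefore get an exact relation $\bar\omega\cdot k=\sigma'\mu_{j'}-\sigma\mu_j$. By Lemma 2.1 and simplicity, either $k=0$ or the second alternative holds. In both cases $|k|\le2$.

For $q\ge0$, inequality (4.1) is part of $(\mathbf{S3})_q$. If $|\theta|\le K_q^{5/2}$, it gives $|k|\le K_q^2$, and we apply the case $q-1$. Otherwise $|k|\le|\theta|^{4/5}$, so $\theta$ and $\theta'$ are large and have the same sign. ∎

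A site that is not $(n-1)$-bad is regular or has a level $q<n$.

**Lemma 5.2 (Good sites).** *There is $\beta:\mathbb Z^\nu\to[0,\infty)$ with $\sum_k\langle k\rangle\beta(k)\le C_*/\Gamma$ such that the following holds for all $\theta$ and $h$. At a regular site,*
$$|h(\ell)|\le|L_nh(\ell)|+\sum_{|k|\le r_n}\beta(k)|h(\ell+k)| .$$
*At a site of level $q<n$, with $\varrho=\varrho_q(\theta_\ell)$,*
$$|h(\ell)|\le K_q^{2\tau}\max_{B(\ell,\varrho)}|L_nh|+\sum_{|k|\le\varrho+r_n}\beta(k)|h(\ell+k)| .$$

*Proof.* At a regular site the diagonal part has an inverse of norm at most $\Gamma^{-1}$. At a site of level $q$, use $(\mathbf{S2})_q$ and $L_q=L_n+(V_q-V_n)$. Since $\varrho\le K_{q+2}$, we may take

$$\beta:=\Gamma^{-1}\|V_n(\cdot)\|_{L^\infty}+\sum_{q<n}\mathbf 1_{B_{K_{q+2}}}*\big(K_q^{-\tau}\delta_0+K_q^{2\tau}\|(V_n-V_q)(\cdot)\|_{L^\infty}\big).$$

The bound on $\beta$ follows from (4.2). ∎

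We shall iterate these inequalities as follows. If $|h(\ell)|\le E+\frac12\max_{B(\ell,R)}|h|$ at all sites of $B(\ell_0,jR)$, then

$$|h(\ell_0)|\le2E+2^{-j}\max_{B(\ell_0,jR)}|h| . \tag{5.1}$$

### 5.2 The tangential sites

Let $\mathbb S:=\{\pm e_1,\dots,\pm e_\nu\}$ and $W(\ell):=\min\{\langle\ell\rangle^{2\tau},K_n^{\tau/100}\}$.

**Lemma 5.3 (Concentration).** *Let $|\theta|\le C\varepsilon$, and suppose that some site of $\mathbb S$ is $(n-1)$-bad. Then every $h$ supported in $B_{2K_n}$ satisfies*
$$\|(1-Q)h\|\le\frac{C_*}{\Gamma}\|h\|+C\|W(1-Q)L_n(\theta)h\| .$$

*Proof.* By Lemma 5.1, no site of $B_{2K_n}\setminus\mathbb S$ is $(n-1)$-bad. By the same lemma, a site $\ell\notin\mathbb S$ of level $q$ satisfies $|\ell|\ge K_q^2-1$.

For such a site $\varrho_q(\theta_\ell)\le|\ell|/4$. So the ball in Lemma 5.2 avoids $\mathbb S$, and its points $\ell'$ satisfy

$$K_q^{2\tau}\le\min\{C\langle\ell'\rangle^\tau,K_{n-1}^{2\tau}\}.$$

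Each $\ell'$ lies in at most $C\langle\ell'\rangle^\nu$ of these balls. Taking $\ell^2$ norms in Lemma 5.2 and using Young's inequality bounds the part of $h$ outside $\mathbb S$ as claimed.

At the site $\pm e_i$, the diagonal part has an inverse of norm $O(\varepsilon)$ on $\phi_i^\perp$. This bounds the remaining part of $(1-Q)h$. ∎

**Lemma 5.4.** *A tangential number of level $n$ is not $n$-resonant.*

*Proof.* Write the number as $\theta+\sigma\omega_i$ and put $\vartheta:=\theta/\varepsilon$. Then $K_n^{-\tau/4}<|\vartheta|\le C$. If the claim fails, there is $h$ supported in $B_{2K_n}$ with $\|h\|=1$ and $\|L_n(\theta)h\|<K_n^{-\tau}$. We have

$$L_n(\theta)=L_n(0)-\vartheta\,\Omega,\qquad\Omega:=2\,\omega\cdot\ell+\theta .$$

Let $Z_i(\ell):=\ell_i\,U_n(\ell)$. Up to a constant factor, these are the Fourier coefficients of $\partial_{\varphi_i}U_n$. Differentiating $\mathcal F(U_n)$ in $\varphi_i$ and using $(\mathbf{S1})_n$ and (4.3), we get $\|L_n(0)Z_i\|\le K_n^{-\tau}$. Since $U_n-U_*=o(1)$ in $C^p$,

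$$Z_i=\tfrac12\sqrt{\xi_i}\,(\delta_{e_i}-\delta_{-e_i})\phi_i+o(1),\qquad \Omega Z_i=\omega_i\sqrt{\xi_i}\,(\delta_{e_i}+\delta_{-e_i})\phi_i+o(1), \tag{5.2}$$

also in the norm with weight $W$.

We can therefore write $h=Z+h'$, where $Z=\sum z_iZ_i$, $|z|\le C$, and $Qh'$ is even in $\ell$. Then

$$L_n(\theta)h'=\vartheta\,\Omega Z+O(K_n^{-\tau}). \tag{5.3}$$

Put $\eta:=K_n^{-9\tau/10}$. Lemma 5.3 and (5.2) give

$$\|(1-Q)h'\|\le\frac{C_*}\Gamma\|h'\|+o(1)|\vartheta||z|+\eta .$$

Pairing $L_n(\theta)h$ with $Z_i$ gives $|\langle h,\Omega Z_i\rangle|\le CK_n^{-\tau}/|\vartheta|$. By parity, $\langle Z,\Omega Z_i\rangle=\theta\langle Z,Z_i\rangle=O(\varepsilon|\vartheta||z|)$. Subtracting, and using (5.2) and the evenness of $Qh'$, we obtain

$$\|Qh'\|\le o(1)\big(\|h'\|+|\vartheta||z|\big)+\eta/|\vartheta| .$$

Together these bounds give $\|h'\|\le o(1)|\vartheta||z|+C\eta/|\vartheta|$.

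The operator $QL_n(\theta)$ is bounded by a constant $C$. So applying $Q$ to (5.3) gives $|\vartheta||z|\le C\|h'\|+\eta$. It follows that

$$1=\|h\|\le C|z|+\|h'\|\le C\eta\,\vartheta^{-2}\le CK_n^{-2\tau/5},$$

which is a contradiction. ∎

### 5.3 Proof of $(\mathbf{S2})_n$

Let $\theta$ have level $n$. It is not $n$-resonant, by Definition 4.1 or by Lemma 5.4. Set

$$E:=\max_{B_\varrho}|L_nh|,\qquad H:=\max_{B_\varrho}|h| .$$

We claim that there is a set $Y$, with $0\in Y\subset B_{\varrho/2}$, such that

$$|h|\le2K_{n-1}^{2\tau}E+O(K_n^{-\infty})H \tag{5.4}$$

at all sites within distance $r_n$ of both $Y$ and its complement.

*Case $|\theta|\ge K_{n-1}$.* Let $S\subset B_{|\theta|^{2/3}}$ be the cluster of $0$ given by Proposition 3.1, and put $D:=|\theta|^\gamma$. All sites at a distance in $(0,D]$ from $S$ are regular. Take $Y:=\{\ell:\operatorname{dist}(\ell,S)\le D/2\}$. Then (5.4) follows from Lemma 5.2 and (5.1), with $R=r_n$ and $j=\lfloor K_{n-1}^{\gamma/2}/4\rfloor$.

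*Case $|\theta|<K_{n-1}$.* By Lemma 5.1, no site with $K_{n-1}^2<|\ell|\le K_n^2$ is $(n-1)$-bad. Take $Y:=B_{K_{n-1}^3}$. In the annulus $\frac12K_{n-1}^3\le|\ell|\le2K_{n-1}^3$, the inequalities of Lemma 5.2 have range at most $CK_{n-1}^{9/4}$. So (5.4) again follows from (5.1).

Now $L_n(\mathbf 1_Yh)=\mathbf 1_YL_nh+[V_n,\mathbf 1_Y]h$, and the commutator involves only the sites covered by (5.4). Since $\theta$ is not $n$-resonant,

$$|h(0)|\le K_n^\tau\|L_n(\mathbf 1_Yh)\|\le K_n^{\tau+O(1)}\big(K_{n-1}^{2\tau}E+O(K_n^{-\infty})H\big).$$

This implies $(\mathbf{S2})_n$. ∎

### 5.4 Inversion at $\theta=0$

Write $K:=K_n$. On even sequences supported in $B_K$, consider the operator with an absorbing layer

$$\widetilde L:=\Pi_KL_n(0)\Pi_K+i\,\Pi_{K/2}^\perp .$$

**Lemma 5.5 (Localized inverse).** *The operator $\widetilde L$ is invertible, with $\|\widetilde L^{-1}\|\le K^\tau$. For $K^{5/6}\le R\le K^{11/12}$, the operator $\Pi^\perp_{9R/10}\widetilde L^{-1}\Pi_{R/2}$ has norm and Lipschitz constant $O(K^{-\infty})$.*

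*Proof.* By (2.1), the restriction of $QL_n(0)Q$ to even sequences is the matrix $2\sqrt{\xi_i}\,\mathcal A_{ik}\sqrt{\xi_k}$, up to $o(1)$. This matrix is invertible by the twist condition. So, for even $h$,

$$\|Qh\|\le C_*\big(\|L_n(0)h\|+\|(1-Q)h\|\big).$$

Combined with Lemma 5.3, this gives $\|h\|\le CK^{\tau/100}\|L_n(0)h\|$ for even $h$ supported in $B_K$.

Let $\widetilde Lh=y$. Taking the imaginary part of $\langle\widetilde Lh,h\rangle$ gives $\|\Pi^\perp_{K/2}h\|^2\le\|y\|\|h\|$. On the whole lattice,

$$\|L_n(0)h\|\le\|y\|+C\|\Pi_{K/2}^\perp h\| .$$

Hence $\|h\|\le CK^{\tau/50}\|y\|$. Since $\widetilde L$ has compact resolvent, it is invertible.

Now let $y$ be supported in $B_\rho$, with $K^{4/5}\le\rho\le K/4$. In the annulus $\rho<|\ell|\le K/2$ we have $L_n(0)h=0$. There no site is $(n-1)$-bad, and the inequalities of Lemma 5.2 have range at most $CK^{3/4}$.

By (5.1), $h$ is $O(K^{-\infty})\|y\|$ within distance $r_n$ of the sphere $|\ell|=1.1\rho$. So the same bound holds for $\widetilde L\Pi^\perp_{1.1\rho}h$, which is a commutator supported there. Therefore

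$$\|\Pi_{1.1\rho}^\perp\widetilde L^{-1}\Pi_\rho\|=O(K^{-\infty}).$$

Finally, $\widetilde L(\xi)-\widetilde L(\xi')$ has range $r_n$ and norm at most $CK^2|\xi-\xi'|$. The Lipschitz bound follows from the resolvent identity, applying the last estimate to each of the two inverses. ∎

## 6. Measure estimates

In this section we prove $(\mathbf{S3})_n$. We write $K:=K_n$ and

$$\mathcal R:=\{(\xi,\theta):\ \xi\in\mathcal O_{n-1},\ \theta\text{ is }n\text{-bad},\ |\theta|\le K_{n+2}\}.$$

**Lemma 6.1 (Motion of the bad numbers).** *The set $\mathcal R$ is a union of at most $K^{\tau/10}$ pieces. On each piece $\varrho=\varrho_n(\theta)$ is constant, and any two points of a piece satisfy*
$$|\theta-\theta'|\le C\varepsilon\big(\varrho\,|\xi-\xi'|+K^{-\tau/4}\big). \tag{6.1}$$

*Proof.* The tangential numbers form $2\nu$ such pieces, by Definition 4.1. We treat the positive normal numbers; the negative ones are handled in the same way.

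Put $\eta:=K^{-\tau/(100\nu)}$. The singular numbers with $|\theta|\le K_{n+2}$ lie in $K^{O(1)}$ intervals of length $C\varepsilon$. We split $\mathcal R$ into cells according to the value of $\varrho$, a cube of side $\eta^3$ containing $\xi$, and an interval of length $\varepsilon\eta^3$ containing $\theta$. There are at most $K^{O(1)}\eta^{-3(\nu+1)}$ cells. Fix one, and a point $(\xi_0,\theta_0)$ of it.

*Step 1: removing boundary states.* Let $P:=\Pi_{2\varrho}-\Pi_\varrho$. For $\varsigma\in[0,1]$ define the self-adjoint operator

$$M_\varsigma:=\Pi_{2\varrho}L_n(\theta_0)\Pi_{2\varrho}+\varsigma P\qquad\text{on }B_{2\varrho},\text{ at }\xi=\xi_0 .$$

Its ordered eigenvalues $E_\alpha(\varsigma)$ are nondecreasing in $\varsigma$. By (H2), only $K^{O(1)}$ of them can be smaller than $1$. The usual spectral averaging identity gives

$$\int_0^1\operatorname{tr}\big(P\,\mathbf 1_{[-\eta,\eta]}(M_\varsigma)\big)\,d\varsigma=\sum_\alpha\int_0^1\mathbf 1_{\{|E_\alpha|\le\eta\}}E_\alpha'\,d\varsigma\le K^{O(1)}\eta .$$

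Fix $\varsigma$ for which the trace is at most $K^{O(1)}\eta$.

Let $h$ be a unit vector with $\|M_\varsigma h\|\le2\eta^2$. It lies within $2\eta$ of the spectral subspace of $[-\eta,\eta]$, so $\|Ph\|\le K^{O(1)}\eta^{1/2}$. Extending $h$ by zero, we obtain

$$\|L_n(\theta_0)h\|\le K^{O(1)}\eta^{1/2}. \tag{6.2}$$

*Step 2: definiteness.* Let $w(\ell):=(1+|\theta_\ell|)^{1/2}$, with $\theta_\ell$ computed at $(\xi_0,\theta_0)$. We claim that every unit vector $h$ supported in $B_{2\varrho}$ and satisfying (6.2) obeys

$$\sum_\ell\theta_\ell|h(\ell)|^2\ge c\,\|wh\|^2 . \tag{6.3}$$

If $\theta_0\ge K^2$, then $\theta_\ell\ge\theta_0/2$ on all of $B_{2\varrho}$, and (6.3) is clear.

Otherwise $2\varrho\le K^2$. By Lemma 5.1, all $(n-1)$-bad sites of $B_{2\varrho}$ are then positive. Being singular, they satisfy $\theta_\ell\ge w(\ell)^2/C_*$.

At the other sites we use Lemma 5.2 and the inequality $w(\ell)\le C_*\langle k\rangle w(\ell+k)$. The $\ell^2$ norm of $wh$ over these sites is at most

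$$\frac{C_*}\Gamma\|wh\|+K^{2\tau/\chi+O(1)}\eta^{1/2}\le\Big(\frac{C_*}\Gamma+o(1)\Big)\|wh\| .$$

Since $\Gamma$ is large, (6.3) follows.

*Step 3: variation of the eigenvalues.* For $(\xi,\theta)$ in the cell, let

$$M(\xi,\theta):=\Pi_{2\varrho}L_n(\theta)\Pi_{2\varrho}+\varsigma P,$$

with the value of $\varsigma$ fixed above. The number $\theta$ is $n$-resonant, and $P$ annihilates sequences supported in $B_\varrho$. So some ordered eigenvalue $E_\alpha$ of $M(\xi,\theta)$, with $\alpha\le K^{O(1)}$, satisfies $|E_\alpha|\le K^{-\tau}$. We split the cell into pieces according to $\alpha$. In total there are at most $K^{\tau/10}$ pieces.

Take two points of a piece, and interpolate $\theta$, $\omega$ and $V_n$ linearly between them. Along this path the operator stays within $K^{O(1)}\eta^3$ of $M_\varsigma$. Hence $|E_\alpha|\le\eta^2$, and its unit eigenvectors satisfy (6.2) and (6.3). The numbers $\theta_\ell$ move by $o(1)$ along the path, so (6.3) holds for them too.

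Denote by $\Delta$ the differences between the endpoints. Outside finitely many points of the path, first order perturbation theory gives

$$\dot E_\alpha=-\frac2\varepsilon\sum_\ell\theta_\ell\,(\Delta\theta+\Delta\omega\cdot\ell)\,|h(\ell)|^2+\langle\Delta V_n\,h,h\rangle=\kappa\Big(-\frac{2\Delta\theta}\varepsilon+O(\varrho|\Delta\xi|)\Big).$$

Here $\kappa:=\sum_\ell\theta_\ell|h(\ell)|^2\ge c$, and we used (6.3) and (4.3).

If $|\Delta\theta|\ge C\varepsilon\varrho|\Delta\xi|$ with $C$ large, then $\dot E_\alpha$ has a fixed sign and modulus at least $c|\Delta\theta|/\varepsilon$. As $|E_\alpha|\le K^{-\tau}$ at both ends, we get $|\Delta\theta|\le C\varepsilon K^{-\tau}$. This proves (6.1). ∎

*Proof of $(\mathbf{S3})_n$.* Fix $k$ with $K^2<|k|\le K_{n+1}^2$, and fix two pieces. Let $\mathcal Z$ be the set of $\xi$ for which there is $\theta$ such that:

- $(\xi,\theta)$ lies in the first piece;
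- $(\xi,\theta+\omega\cdot k)$ lies in the second piece;
- $|\theta|^{4/5}<|k|$.

If $\mathcal Z$ is not empty, the values of $\varrho$ on both pieces are $o(1)|k|$. So (6.1) gives, for $\xi,\xi'$ in the closure of $\mathcal Z$,

$$|\mathcal B(\xi-\xi')\cdot k|\le o(1)\,|k|\,|\xi-\xi'|+CK^{-\tau/4}.$$

On a line parallel to $\mathcal B^\top k$, the left side is at least $c|k||\xi-\xi'|$. By Fubini's theorem, $|\overline{\mathcal Z}|\le CK^{-\tau/4}$.

We define $\mathcal O_n$ by removing from $\mathcal O_{n-1}$ all the sets $\overline{\mathcal Z}$. The total measure removed is at most $K^{O(1)+\tau/5-\tau/4}\le K^{-1}$.

If $|\theta|\le K_{n+1}^3$ and $|k|\le K_{n+1}^2$, then $\theta$ and $\theta+\omega\cdot k$ both have modulus at most $K_{n+2}$. So a violation of (4.1) would place $\xi$ in one of the removed sets. ∎

## 7. Proof of Theorem 4.2

It remains to prove $(\mathbf{S1})_{n+1}$. Write $K:=K_n$ and $s:=s_n$.

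For real even $y$ let $Gy:=\operatorname{Re}\widetilde L^{-1}y$, the real part being taken on each Fourier coefficient. The operator $L_n(0)$ is real, so $L_n(0)Gy=y$ on $B_{K/2}$. The equation also expresses $A\widetilde L^{-1}y$ in terms of $y$ and $\widetilde L^{-1}y$. Hence Lemma 5.5 and the resolvent identity give, for $y$ supported in $B_K$,

$$\|\Pi_RGy\|^{\rm lip}_{D(A)}\le K^{2\tau+O(1)}\|y\|^{\rm lip}_{L^2}\qquad\text{for all }R .$$

Set $I:=\chi(s+1)$ and $R_i:=K^{\frac56+\frac i{12I}}$. Starting from $v_0:=U_n$, define for $0\le i<I$

$$v_{i+1}:=v_i+h_i,\qquad h_i:=-\Pi_{R_{i+1}}\,G\,\Pi_{R_{i+1}/2}\,\mathcal F(v_i).$$

Each $v_i$ is real and even, of degree at most $R_i$. With $e_i:=\|\mathcal F(v_i)\|^{\rm lip}_{L^2}$, we have

$$\|h_i\|^{\rm lip}_{D(A)}\le K^{3\tau}e_i .$$

We show by induction that $e_i\le K^{-s-i}$. Writing $R:=R_{i+1}$, we have the identity

$$\mathcal F(v_{i+1})=\Pi^\perp_{R/2}\,g(v_i)-[V_n,\Pi_R]\,G\,\Pi_{R/2}\mathcal F(v_i)+\Big(\int_0^1\partial_Ug(v_i+th_i)\,dt-V_n\Big)h_i .$$

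The first term is $O(K^{-\infty})$ by (2.3), since $R_{i+1}/R_i=K^{1/(12I)}$. The second is $O(K^{-\infty})$ by Lemma 5.5.

By the inductive bounds, $v_i+th_i$ is within $2K^{3\tau-s}$ of $U_n$. So, by (4.3), the third term is at most

$$C\big(K^{-4\tau}+K^{3\tau-s}\big)K^{3\tau}e_i\le K^{-2}e_i .$$

Thus $e_{i+1}\le K^{-s-i-1}$, provided $K\ge K_*(s)$ for a threshold $K_*(s)$ independent of $n$ and $\varepsilon$.

Put $U_{n+1}:=v_I$. Its degree is at most $K_n$, and

$$\|\mathcal F(U_{n+1})\|^{\rm lip}_{L^2}\le K_{n+1}^{-s-1},\qquad\|U_{n+1}-U_n\|^{\rm lip}_{D(A)}\le2K_n^{3\tau-s}.$$

We take $K_0\ge K_*(s_0)$. We set $s_{n+1}:=s_n+1$ if $K_{n+1}\ge K_*(s_n+1)$, and $s_{n+1}:=s_n$ otherwise. Then $K_n\ge K_*(s_n)$ for every $n$, and $s_n\to\infty$. This proves $(\mathbf{S1})_{n+1}$ and closes the induction. ∎
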